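\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}

\begin{document}
\title[Forms over power series fields]{Nonsingular forms over power series fields in three variables}
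\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nonsingular form of degree $d$ in at least $576\,d^5$ variables over $\C((x,y,z))$ has a nontrivial zero. Thus polynomially many variables suffice for such forms, as the $C_3$ property would predict. The $C_3$ property itself is not reached.

This is deduced from an existence theorem for unimodular zeros of forms of large rank over Tate rings, valid in every dimension. It applies also to smooth hypersurfaces over affinoid algebras. The proof glues local zeros on the Berkovich spectrum by smoothing chains of rational curves, with high powers of an analytic function in place of cut-off functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main result of this text is a theorem of Tsen--Lang type for the fraction field $\C((x,y,z))$ of $\C[[x,y,z]]$: every nonsingular form of degree $d$ in at least $576\,d^5$ variables over this field has a nontrivial zero.

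In detail, we obtain nontrivial zeros in the following situations. The rank of a system of forms is the codimension of a singular locus, as in Birch's theorem (Definition \ref{def-rank}).
\begin{itemize}
\item Systems of $r$ forms of degree at most $d$, whose rank and number of variables are at least $576\,rd^5$, over the fraction field of any three-dimensional excellent henselian local domain with algebraically closed residue field of characteristic zero (Theorem \ref{main}).
\item Smooth hypersurfaces of degree $d$ in $\P^{N-1}_A$, where $A$ is an affinoid algebra of dimension $m$ over $\C_p$ and $N\ge 4\cdot 12^m d^{2m}$. Here the zero is an $A$-point (Corollary \ref{affinoid}).
\end{itemize}
In the first case the rank is that of the system over the fraction field. Nothing is assumed about its degeneration along divisors. Both statements follow from a general result on Tate rings (Theorem \ref{tate-main}).

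It is an old question whether the fraction field of a power series ring in $n$ variables is $C_n$. The published results known to us for $n\ge 2$ rest on quadratic or diagonal forms; they are recalled in \S\ref{sec-tsen}. We know of no earlier bound, polynomial in $d$, which covers all nonsingular forms when $n=3$.

We fall short of the $C_3$ property in two respects: the exponent is $5$ rather than $3$, and forms whose singular locus has small codimension are not covered.

The proof resembles that of the Oka principle (\cite{Gro}, \cite{Fo}). Zeros exist near every point of a Berkovich spectrum, and two of them have to be glued along a wall $|a|=\eps$. They need not be close there. But if they are joined on the wall by a chain of rational curves, we may run through this chain while crossing the wall, taking high powers of $a$ as parameters. The remaining error tends to zero, and is absorbed by a Cousin problem which does not depend on the power. This is an analytic form of the smoothing of chains and combs in \cite{KMM}. Finding the chain is a problem of the original kind, on a space of smaller dimension. For patching methods in dimension two and homogeneous varieties, see \cite{HHK}.

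The local zeros require that $\C((x,y))$ be $C_2$ for arbitrary systems, singular or not. Having no published reference for this, we prove it in the last two sections. The argument there uses ideas of \cite{GHMS} and \cite{Ko99}.

\section{Brief review of Tsen--Lang theory}\label{sec-tsen}

All fields have characteristic zero, and $k$ is algebraically closed. We write $K_n$ for the fraction field of $k[[x_1,\dots,x_n]]$.

A field is $T_i$ if any forms of positive degrees $d_1,\dots,d_r$ in more than $\sum d_l^i$ variables have a nontrivial common zero. The case $r=1$ is the property $C_i$. The field $k$ is $T_0$, and an extension of transcendence degree $j$ of a $T_i$ field is $T_{i+j}$, by Tsen's counting argument (see \cite{La}, \cite{Na}).

\begin{lemma}\label{ake}
Let $F$ be a henselian valued field. Assume that its residue field $\kappa$ has characteristic zero and is $T_i$, and that its value group $\Gamma$ has rational rank $j$. Then $F$ is $T_{i+j}$.
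\end{lemma}

\begin{proof}
By the Ax--Kochen--Ershov theorem \cite{AK}, $F$ is elementarily equivalent to the henselization of $\kappa(t^\gamma:\gamma\in\Gamma)$. This field has transcendence degree $j$ over $\kappa$, and $T_{i+j}$ is expressed by first order sentences.
\end{proof}

\begin{question}
Is $K_n$ a $C_n$ field? Is it at least $C_i$ for some $i$?
\end{question}

$\bullet$ For $n=1$ this is Lang's theorem \cite{La}. The field $K_1$ is even $T_1$, by Lemma \ref{ake}.

$\bullet$ For $n=2$, diagonal forms are treated in \cite{CDLR}, and quadratic forms over finite extensions of $K_2$ in \cite{COP}.

$\bullet$ For $n=3$, quadratic forms in nine variables are isotropic \cite{Hu}.

$\bullet$ The exponent $n$ cannot be lowered. The diagonal form whose coefficients are the $d^n$ monomials with exponents less than $d$ is nonsingular and anisotropic.

Weierstrass preparation makes the coefficients of a diagonal form polynomial in one variable, because units are $d$-th powers. This is not available for a general form, which has moduli.

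\begin{definition}\label{def-rank}
The rank $\rk G$ of a form $G$ over a field is the codimension of $\{\nabla G=0\}$ in affine space; it is infinite if $G$ is linear and nonzero. The rank of a system $F=(F_1,\dots,F_r)$ of forms of given positive degrees is the least rank of a nontrivial linear combination, over the algebraic closure, of members of the same degree.
\end{definition}

This is a variant of Birch's invariant \cite{Bi}. A nonsingular form of degree $d\ge2$ in $N$ variables has rank $N$. The rank is lower semicontinuous in families. A zero of $F$ is called nonsingular if the gradients $\nabla F_l$ are independent there.

\section{Review of Tate rings}

Let $A$ be a complete, strongly Noetherian Tate ring, with a topologically nilpotent unit $\sigma$. Our two examples are the affinoid algebras, and the rings $R[1/\sigma]$ with $R$ Noetherian and $\sigma$-adically complete. Let $\cM$ be the compact space of continuous multiplicative seminorms on $A$ with $|\sigma|=\frac12$. The completed residue field at $\omega\in\cM$ is denoted by $\cH(\omega)$.

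A Laurent domain $V\subset\cM$ is given by finitely many inequalities $|a|\le\eps$ or $|a|\ge\eps$, with $a\in A$ and $\eps\in2^{\Q}$. It is the spectrum of a Noetherian Banach ring $\cO(V)$. We use the following standard facts (\cite[Ch.~1]{Be}, \cite[\S2]{Hub}, \cite[\S\S2, 8]{KL}).

1. Every maximal ideal of $\cO(V)$ is the kernel of a point of $V$. An element of absolute value $<1$ everywhere on $V$ is topologically nilpotent.

2. Let $V_-,V_+,V_0$ be the parts of $V$ where $|a|\le\eps$, $|a|\ge\eps$, $|a|=\eps$. For a finite projective $\cO(V)$-module $T$, the sequence
\[
0\to T(V)\to T(V_-)\oplus T(V_+)\to T(V_0)\to0
\]
is exact. Finite projective modules on $V_\pm$, identified on $V_0$, come from $V$.

3. A continuous linear surjection of Banach $A$-modules is open.

By 1 and 2, sections of a quasi-projective $\cO(V)$-scheme over $\cO(V_\pm)$ which agree over $\cO(V_0)$ come from a section over $\cO(V)$.

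\begin{definition}
A cell is a subset $\Sigma\subset\cM$ given by any number of inequalities $|a|\le\eps$ or $|a|\ge\eps$, with $\eps>0$ real. A neighbourhood of $\Sigma$ is a Laurent domain whose inequalities are strict on $\Sigma$. We put $\cO(\Sigma)=\varinjlim\cO(V)$, the limit being over these neighbourhoods.
\end{definition}

Points are cells, $\cO(\cM)=A$ and $\cO(\emptyset)=0$. By compactness, every open set containing $\Sigma$ contains a neighbourhood of $\Sigma$. Schemes and morphisms over $\cO(\Sigma)$ are always taken to be defined over some $\cO(V)$. Given $a$ and $\eps$, we write $\Sigma_-,\Sigma_+,\Sigma_0$ as in fact 2, and call $\Sigma_0$ the {\em wall}.

\begin{lemma}\label{chart}
Let $Y$ be smooth and quasi-projective over a complete Tate ring $B$, let $v\in Y(B)$, and put $T_v=v^*T_{Y/B}$. For each Banach $B$-algebra $B'$ there is a bijection $\exp_v$, functorial in $B'$, from a neighbourhood of $0$ in $T_v\otimes B'$ onto a neighbourhood of $v$ in $Y(B')$. In these charts a morphism is given near $0$ by a convergent power series, whose linear term is its differential.
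\end{lemma}

\begin{proof}
The section lies in an affine open subset of $Y$. Indeed, first remove a hyperplane complementary to $v$. Then invert a function which equals $1$ on $v$ and vanishes on the boundary of $Y$. Let $I$ be the ideal of the section in this open set. A splitting of $I\to I/I^2$ gives a morphism to the vector bundle $T_v$, \'etale along $v$. Apply the inverse function theorem to it.
\end{proof}

\begin{lemma}\label{local}
If $Y$ is smooth over $\cO(\omega)$, the image of $Y(\cO(\omega))$ is dense in $Y(\cH(\omega))$.
\end{lemma}

\begin{proof}
The ring $\cO(\omega)$ is local, with dense image in $\cH(\omega)$. Near a given point, $Y$ is open in a hypersurface $P(u,t)=0$ on which $P'=\partial P/\partial t$ is invertible. Approximate the coordinates $(u,t)$ of the point by elements of $\cO(\omega)$. We look for a root of the form $t-sP/P'$. It suffices to solve an equation $s=1+\sum_{j\ge2}c_js^j$ with $|c_j(\omega)|<1$. The $c_j$ are topologically nilpotent on a neighbourhood of $\omega$, so it has a solution there.
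\end{proof}

\begin{lemma}\label{cutting}
Consider a property of the cells contained in a given cell $\Sigma^*$. Assume that:
\begin{enumerate}
\item it holds for the empty set and for points;
\item if it holds for $\Sigma$, it holds for all such cells inside some neighbourhood of $\Sigma$;
\item for $\eps$ outside a fixed countable set, and for any $a$, it holds for $\Sigma$ as soon as it holds for $\Sigma_-$ and $\Sigma_+$.
\end{enumerate}
Then it holds for $\Sigma^*$.
\end{lemma}

\begin{proof}
Otherwise (ii), compactness and Zorn's lemma give a minimal cell $\Sigma$ for which it fails. By (i) there are $\omega,\omega'\in\Sigma$ and $a\in A$ with $|a(\omega)|<|a(\omega')|$. Choose $\eps$ strictly between these values, outside the countable set. Both $\Sigma_\pm$ are smaller than $\Sigma$, contradicting (iii).
\end{proof}

\section{Zeros of forms over Tate rings}

\subsection{Smoothing a chain across a wall}

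Fix a cell $\Sigma$ with a wall $\Sigma_0=\{|a|=\eps\}$. Let $Y$ be a smooth quasi-projective $\cO(\Sigma)$-scheme with an action of $\G_m$. In the applications, $Y$ is either a punctured cone, or projective with the trivial action. Let $v_\pm\in Y(\cO(\Sigma_\pm))$.

\begin{definition}\label{def-chain}
A chain from $v_-$ to $v_+$ consists of a smooth quasi-projective $\cO(\Sigma_0)$-scheme $S$, a section $s$ of $S$, and $\G_m$-equivariant morphisms
\[
\Phi_i:S\times(\A^2\setminus0)\to Y\qquad(1\le i\le l),
\]
subject to the following conditions.
\begin{enumerate}
\item There are morphisms $e_0,\dots,e_l:S\to Y$ with $\Phi_i(\,\cdot\,;1,0)=e_{i-1}$ and $\Phi_i(\,\cdot\,;0,1)=e_i$.
\item $e_0(s)=v_-$ and $e_l(s)=v_+$.
\item Each $e_i$ is smooth, and so is $(e_0,e_l):S\to Y\times Y$.
\end{enumerate}
\end{definition}

Distances in projective space over a valued field are measured by $\max|v_\alpha w_\beta-v_\beta w_\alpha|/|v||w|$.

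\begin{proposition}\label{gluing}
If there is a chain from $v_-$ to $v_+$, then $Y$ has a section $v$ over an arbitrarily small neighbourhood $U$ of $\Sigma$.

Assume moreover that $Y$ is projective with the trivial action, and let $\eta>0$. Then we can arrange that, for all $\omega\in U$, the point $v(\omega)$ is within $\eta$ of $v_-(\omega)$, of $v_+(\omega)$, or of a point $\Phi_i(s(\omega);1,z)$ with $z\in\cH(\omega)^*$.
\end{proposition}

\begin{proof}
By compactness there are a neighbourhood $U$ of $\Sigma$ and numbers $\eps_0<\dots<\eps_l$ in $2^\Q$, with $\eps_0<\eps<\eps_l$, such that the following holds. The section $v_-$ is defined on $U\cap\{|a|\le\eps_l\}$, the section $v_+$ on $U\cap\{|a|\ge\eps_0\}$, and the chain on $B=U\cap\{\eps_0\le|a|\le\eps_l\}$. Inside $U$ put
\[
U_-=\{|a|\le\eps_0\},\quad B_i=\{\eps_{i-1}\le|a|\le\eps_i\},\quad U_+=\{|a|\ge\eps_l\},
\]
and $C_i=\{|a|=\eps_i\}$.

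Choose monomials $\zeta_i$ in $a$ and $\sigma^{\pm1}$ with $|\zeta_i|<1$ on $C_{i-1}$ and $|\zeta_i|>1$ on $C_i$. They are units where $|a|\ge\eps_0$. Put $z_i=\zeta_i^M$. As $M\to\infty$, the tuple
\[
\delta_M=\bigl(z_i|_{C_{i-1}},\ z_i^{-1}|_{C_i}\bigr)_{1\le i\le l}
\]
tends to zero.

We look for small $u_\pm\in T_{v_\pm}(U_\pm)$ and $\tau_i\in T_s(B_i)$ such that, with $s_i=\exp_s\tau_i$,
\begin{equation}\label{match}
\begin{aligned}
\exp_{v_-}u_-&=\Phi_1(s_1;1,z_1)&&\text{on }C_0,\\
\Phi_i(s_i;z_i^{-1},1)&=\Phi_{i+1}(s_{i+1};1,z_{i+1})&&\text{on }C_i\quad(0<i<l),\\
\Phi_l(s_l;z_l^{-1},1)&=\exp_{v_+}u_+&&\text{on }C_l.
\end{aligned}
\end{equation}
Given a solution, consider the sections
\[
\exp_{v_-}u_-,\qquad (z_1\cdots z_{i-1})\cdot\Phi_i(s_i;1,z_i),\qquad(z_1\cdots z_l)\cdot\exp_{v_+}u_+
\]
over $U_-$, $B_i$ and $U_+$. By equivariance they agree on the $C_i$, and so they glue to a section over $U$.

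Read the equation on $C_i$ in the chart at $e_i(s)$. By Lemma \ref{chart}, the system \eqref{match} becomes $\Psi(u,\delta_M)=0$, where $u=(u_-,\tau_1,\dots,\tau_l,u_+)$. Here $\Psi$ is a convergent power series between Banach modules, and neither $\Psi$ nor these modules depend on $M$. We have $\Psi(0,0)=0$, and the derivative with respect to $u$ at the origin is
\[
Lu=\Bigl(de_0(\tau_1)-u_-,\ \bigl(de_i(\tau_{i+1}-\tau_i)\bigr)_{0<i<l},\ u_+-de_l(\tau_l)\Bigr).
\]

We check that $L$ is onto $\bigoplus_iT_{e_i(s)}(C_i)$. Let $\xi\in T_{v_-}(C_0)$. By fact 2, $\xi=\xi'-u_-$ with $\xi'\in T_{v_-}(B)$ and $u_-\in T_{v_-}(U_-)$. Since $(e_0,e_l)$ is smooth, some $\tau\in T_s(B)$ has $de_0(\tau)=\xi'$ and $de_l(\tau)=0$. Taking all $\tau_i=\tau$ and $u_+=0$, we obtain $(\xi,0,\dots,0)$. The last summand is treated in the same way.

Now let $0<i<l$ and $\xi\in T_{e_i(s)}(C_i)$. Lift $\xi$ to $T_s(C_i)$. Write the lift as $\tau^+-\tau^-$, with $\tau^+$ defined on $B\cap\{|a|\ge\eps_i\}$ and $\tau^-$ on $B\cap\{|a|\le\eps_i\}$. Take $\tau_j=\tau^-$ for $j\le i$ and $\tau_j=\tau^+$ for $j>i$. This gives $\xi$ modulo the first and last summands. So $L$ is onto.

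By fact 3 there is a constant $C$ such that each $\xi$ has a preimage of norm at most $C\|\xi\|$. On a small ball, and for $M$ large, the map $\Psi(\,\cdot\,,\delta_M)-L$ has Lipschitz constant at most $1/(2C)$. Moreover $\Psi(0,\delta_M)\to0$. Successive approximation therefore gives a solution $u$ of \eqref{match}, and $u\to0$ as $M\to\infty$.

For the last assertion, note that $\Phi_i(s_i;\cdot)$ is then uniformly close to $\Phi_i(s;\cdot)$ on $B_i\times\P^1$. This follows from Lemma \ref{chart} over $\cO(B_i)\langle z\rangle$, applied to the two standard discs of $\P^1$.
\end{proof}

\subsection{Chains of lines on systems of large rank}

Let $F=(F_1,\dots,F_r)$ be a system of forms of degrees $d_l\le d$ in $N$ variables. Expand
\[
F_l(z_0v+z_1w)=\sum_{e=0}^{d_l}z_0^{d_l-e}z_1^e\,F_{l,e}(v,w).
\]
Let $F^v$ be the system of the $F_{l,e}(v,w)$ with $e\ge1$, viewed as forms in $w$.

We call $(v,w)$ {\em free} if the gradients of the members of $F^v$ at $w$ are independent. These gradients are the coefficients of the $\nabla F_l(z_0v+z_1w)$. Hence freeness is symmetric in $v$ and $w$.

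Let $F^{v,v'}$ be the system in the $2N$ variables $(w,w')$ which consists of $F^v(w)$, of $F^{v'}(w')$, and of the $F_{l,e}(w,w')$ with $0<e<d_l$. It has at most $3dr$ members. If $v,v'$ are zeros of $F$, it expresses that $F$ vanishes on the spans of $(v,w)$, $(w,w')$ and $(w',v')$.

\begin{lemma}\label{ranks}
Over a field, assume that $\rk F\ge\rho$, and let $1\le\rho'\le\min(\rho,N)$.
\begin{enumerate}
\item The points where the $\nabla F_l$ are dependent form a set of codimension at least $\rho-r$.
\item The non-free pairs form a set of codimension at least $\rho-rd$.
\item The points $v$ with $\rk F^v<\rho'$ form a set of codimension at least $\rho-\rho'-r$.
\item If $F^v$ and $F^{v'}$ have rank at least $\rho'$, so has $F^{v,v'}$.
\end{enumerate}
\end{lemma}

The sets in (i)--(iii) are closed cones, also when $F$ varies in a family.

\begin{proof}
We use two remarks. The zero set of polynomials of degree at most $e$ has dimension at most that of the zero set of their homogeneous parts of degree $e$. And if a cone meets a linear subspace in codimension at least $\rho$, then it has itself codimension at least $\rho$. In particular, restriction to a subspace does not increase the rank of a form.

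(i) For a fixed $\mu\ne0$, the set $\{\sum\mu_l\nabla F_l=0\}$ has codimension at least $\rho$, by the first remark. Now let $\mu$ vary in $\P^{r-1}$.

(ii) For a fixed $\mu\neq0$ put
\[
Z_\mu=\Bigl\{(v,w):\sum_{l}\sum_{e\ge1}\mu_{l,e}\nabla_wF_{l,e}(v,w)=0\Bigr\}.
\]
Let $D$ be the largest $d_l$ which occurs. If $D=1$, then $Z_\mu$ is empty. Otherwise take the parts of degree $D-1$ and restrict to $w=tv$. This gives
\[
\sum_{d_l=D}\Bigl(\sum_e\mu_{l,e}\tbinom{D-1}{e-1}t^{e-1}\Bigr)\nabla F_l(v)=0,
\]
and the combination is nontrivial for general $t$. Thus $\codim Z_\mu\ge\rho$. Finally $\mu$ depends on at most $rd$ parameters.

(iii) For a fixed $\mu$, the points $v$ over which the fibre of $Z_\mu$ has codimension less than $\rho'$ form a set of codimension greater than $\rho-\rho'$. Let $\mu$ vary among the combinations involving a single $e$; these depend on at most $r$ parameters.

(iv) Take a nontrivial combination of members of $F^{v,v'}$ of one degree. If it involves a member of $F^v$, its restriction to $w'=0$ has rank at least $\rho'$. The same holds for $F^{v'}$ and $w=0$. In the remaining case, its restriction to $w'=tw$ is a nontrivial combination of the $F_l$ for general $t$.
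\end{proof}

\subsection{Unimodular zeros}

\begin{theorem}\label{tate-main}
Let $A$ be a complete, strongly Noetherian Tate $\Q$-algebra, and let $i\ge1$, $m\ge0$. Assume that every $\cH(\omega)$ is $T_i$ and has a value group of rational rank at most $m+1$.

Let $F$ be a system of $r$ forms of degree at most $d$ in $N$ variables over $A$. If $N$, and the rank of $F$ over each $\cH(\omega)$, are at least
\[
4\cdot12^m\,r\,d^{\,i+m},
\]
then $F$ has a nonsingular zero in $A^N$ whose coordinates generate the unit ideal.
\end{theorem}

\begin{corollary}\label{affinoid}
Let $E$ be a complete non-archimedean $T_i$ field whose value group has rational rank one, for instance $\C_p$ with $i=0$, or $\C((t))$ with $i=1$. Let $A$ be an affinoid $E$-algebra of dimension $m\ge1$. If $N\ge4\cdot12^md^{\,i+2m}$, a smooth hypersurface of degree $d$ in $\P^{N-1}_A$, given by a form over $A$, has an $A$-point.
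\end{corollary}

\begin{proof}[Proof of Theorem \ref{tate-main}]
Say that a cell has {\em depth} $j$ if it is contained in a set $\{|a_1|=\eps_1,\dots,|a_j|=\eps_j\}$, where $2,\eps_1,\dots,\eps_j$ are multiplicatively independent. A cell of depth $m+1$ is empty. Inside a given cell of depth $j$, all walls $|a|=\eps$ have depth $j+1$, except for countably many $\eps$.

Put $r_j=r(3d)^j$ and $\rho_j=4^{m+1-j}r_md^i$. Thus $\rho_0$ is the bound in the theorem. For $j\le m$ we have $\rho_j=4\rho_{j+1}$ and $\rho_{j+1}\ge r_jd^i$.

\begin{claim}
Let $\Sigma^*$ be a cell of depth $j$. Over $\cO(\Sigma^*)$, let $F$ be a system of at most $r_j$ forms of degree at most $d$ in any number $N$ of variables, and let $D\subset\A^N$ be a closed cone containing the zero section. Assume that $\rk F\ge\rho_j$ and $\codim D\ge\rho_j$ over $\cH(\omega)$, for all $\omega\in\Sigma^*$. Then $F$ has a nonsingular zero in $(\A^N\setminus D)(\cO(\Sigma^*))$.
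\end{claim}

The theorem is the case $j=0$, $\Sigma^*=\cM$, $D=0$. The case $j=m+1$ is vacuous, and we argue by descending induction on $j$.

Let $D'$ be the union of $D$ with the cones (i) and (iii) of Lemma \ref{ranks}, for $\rho'=\rho_{j+1}$. Over each $\omega\in\Sigma^*$,
\[
\codim D'\ge\rho_j-\rho_{j+1}-r_j\ge2\rho_{j+1}.
\]
The scheme $Y=\{F=0\}\setminus D'$ is smooth over $\cO(\Sigma^*)$ and stable under $\G_m$. We apply Lemma \ref{cutting} to the property $Y(\cO(\Sigma))\ne\emptyset$. Its condition (ii) is clear.

For $\omega\in\Sigma^*$, a general subspace of $\cH(\omega)^N$ of dimension $2\rho_{j+1}$ meets $D'$ only at the origin. As $2\rho_{j+1}>r_jd^i$, it contains a nontrivial zero of $F$. By Lemma \ref{local}, the property holds for points.

Now let $v_\pm\in Y(\cO(\Sigma_\pm))$, where the wall $\Sigma_0$ has depth $j+1$. Over $\cO(\Sigma_0)$ consider the system $G=F^{v_-,v_+}$. It has at most $r_{j+1}$ members. Since $v_\pm$ avoid $D'$, it has rank at least $\rho_{j+1}$ at each point, by Lemma \ref{ranks}(iv).

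Let $D''\subset\A^{2N}$ be the set of pairs $(w,w')$ which are not free, or for which one of
\[
z_0v_-+z_1w,\qquad z_0w+z_1w',\qquad z_0w'+z_1v_+
\]
lies in $D'$ for some $(z_0:z_1)\in\P^1$. It is a closed cone containing the zero section. At each point of $\Sigma_0$ its codimension is at least
\[
\min(\rho_j-r_jd,\ 2\rho_{j+1}-1)\ge\rho_{j+1}.
\]
By induction, $G$ has a nonsingular zero $(w,w')$ over $\cO(\Sigma_0)$ which avoids $D''$.

Let $S$ be the scheme of quadruples $(p_0,p_1,p_2,p_3)$ such that the three maps $\Phi_\nu=z_0p_{\nu-1}+z_1p_\nu$ send $\A^2\setminus0$ into $Y$. It has the section $s=(v_-,w,w',v_+)$. The morphism $(p_0,p_3):S\to Y\times Y$ is smooth along $s$, because $(w,w')$ is a nonsingular zero of $G$. For the same reason $(v_-,w)$ and $(v_+,w')$ are free. The pair $(w,w')$ is free as it avoids $D''$.

Starting from any $p_\nu$, the scheme $S$ is obtained by adjoining one adjacent point at a time. Each step is smooth along $s$, by freeness and its symmetry. So each $p_\nu:S\to Y$ is smooth along $s$. After shrinking $S$ we have a chain from $v_-$ to $v_+$, and Proposition \ref{gluing} gives $Y(\cO(\Sigma))\neq\emptyset$. This is condition (iii) of Lemma \ref{cutting}.
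\end{proof}

\begin{proof}[Proof of Corollary \ref{affinoid}]
By Noether normalization, each $\cH(\omega)$ is finite over the completion of a field of transcendence degree at most $m$ over $E$. So its value group has rational rank at most $m+1$.

The completion of a $T_j$ field is $T_j$. Indeed, approximating the coefficients gives primitive solutions to every precision, and hence an exact one, by the extension of Greenberg's theorem to complete valuation rings \cite{MB}. Thus $\cH(\omega)$ is $T_{i+m}$, and Theorem \ref{tate-main} applies.
\end{proof}

\section{Power series in three variables}

\begin{theorem}\label{main}
Let $R$ be an excellent henselian local domain of dimension $3$, with algebraically closed residue field $k$ of characteristic zero. Let $F$ be a system of $r$ forms of degree at most $d$ in $N$ variables over its fraction field $K$. If $N$ and $\rk F$ are at least $576\,rd^5$, then $F$ has a nontrivial zero over $K$.
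\end{theorem}

\begin{corollary}
A nonsingular form of degree $d$ in at least $576\,d^5$ variables has a nontrivial zero over $\C((x,y,z))$, over the field of meromorphic germs at $0\in\C^3$, and over their finite extensions.
\end{corollary}

We need the following statement, whose proof occupies \S\S\ref{sec-lift}--\ref{sec-two}.

\begin{proposition}\label{two}
The field $K_2$ is $T_2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Artin--Popescu approximation \cite{Po}, the completion of $R$ is a domain, and a nonzero solution in it gives one in $R$. So let $R$ be complete, and let $F$ have coefficients in $R$. By semicontinuity there is a nonzero $\sigma$ in the maximal ideal such that $F$ has rank at least $576\,rd^5$ modulo every prime of $A=R[1/\sigma]$.

Let $\omega\in\cM$, and let $\mathfrak q=\{a\in R:|a(\omega)|<1\}$. Since $\sigma\in\mathfrak q$, the dimension $j$ of $R/\mathfrak q$ is at most $2$. By Cohen's theorem its fraction field $\kappa(\mathfrak q)$ is finite over $K_j$. Hence it is $T_j$.

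Let $\alpha$ be the rational rank of the value group of $\cH(\omega)$, and $\beta$ the transcendence degree of its residue field over $\kappa(\mathfrak q)$. Abhyankar's inequality \cite{Ab} gives
\[
\alpha+\beta\le\dim R_{\mathfrak q}\le3-j.
\]
So $\alpha\le3$, and $\cH(\omega)$ is $T_3$ by Lemma \ref{ake}. Apply Theorem \ref{tate-main} with $i=3$ and $m=2$.
\end{proof}

\begin{remark}
If $K_j$ is $T_j$ for all $j<n$, the same proof gives the bound $4\cdot12^{n-1}rd^{2n-1}$ over $K_n$. Some hypothesis on singular forms over $K_{n-1}$ is unavoidable. Indeed, if $f$ is any anisotropic form of degree $d$ over $K_{n-1}$, then $f+x_n\sum v_\alpha^d$ is nonsingular and anisotropic over $K_n$. This is why we stop at $n=3$.
\end{remark}

\section{Lifting rational surfaces}\label{sec-lift}

A singular system need not define a rationally connected variety. Here we replace it by one, keeping the solutions provided by Tsen's argument. This is a variant of the main theorem of \cite{GHMS}, for surfaces and with control of degrees.

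Let $W\subset\P^m\times\P^N$ be a closed subset over $k$, with $m\ge1$. Bidegrees of polynomials in $x,y$ are always meant as upper bounds. A {\em surface} is a nonzero $g\in k[x,y]^{m+1}$. A {\em lift} of $g$ is a nonzero $v\in k[x,y]^{N+1}$ such that $(g,v)$ is a $k(x,y)$-point of $W$.

We write $L(a,b;a',b')$ for the property that every surface of bidegree $(a,b)$ has a lift of bidegree $(a',b')$. The pairs $(g,v)$ of these bidegrees form a closed subset of a product of projective spaces. So the property may be tested on the generic $g$, and is invariant under extension of $k$. It is also a closed condition on the coefficients of the equations of $W$.

\begin{definition}
The set $W$ has the lifting property if, for some integer $h$, it satisfies $L(a,b;ha,hb)$ for all $a,b\ge1$.
\end{definition}

\begin{proposition}\label{heart}
Assume that $W$ has the lifting property. Then there is a smooth projective variety $Z\subset\P^m\times\P^{N'}$, with a morphism $Z\to W$ over $\P^m$, such that:
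\begin{enumerate}
\item $Z$ has the lifting property;
\item the components of the geometric generic fibre of $Z\to\P^m$ are rationally connected.
\end{enumerate}
\end{proposition}

We first show that large degrees suffice.

\begin{lemma}\label{zoom}
The property $L(e,e;he,he)$ implies $L(a,b;2ha,2hb)$ for $1\le a,b\le e$.
\end{lemma}

\begin{proof}
We show that $L(a,nb;a',b')$ implies $L(a,b;a',\lfloor b'/n\rfloor)$. The lemma follows by taking $n=\lfloor e/b\rfloor$, and then repeating the argument in the variable $x$.

Let $g$ have bidegree $(a,b)$. Over the field of Puiseux series in $\lambda$, put $\varphi(y)=\lambda^{-1}\prod_{j=1}^n(y-j)$. The surface $g(x,\varphi(y))$ has a lift $v$ of bidegree $(a',b')$. Scale $v$ to have integral coefficients and nonzero reduction $\bar v$. For some $j$, the order $\mu$ of $\bar v$ along $y=j$ is at most $b'/n$.

Substitute $y=j+\lambda u/\prod_{l\ne j}(j-l)$. Then $g(x,\varphi(y))$ reduces to $g(x,u)$. In $v$, the coefficients of the powers $u^l$ with $l>\mu$ have larger valuation than that of $u^\mu$. After rescaling, $v$ therefore reduces to a lift of $g(x,u)$ of bidegree $(a',\mu)$.
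\end{proof}

\begin{proof}[Proof of Proposition \ref{heart}]
We may assume that $W$ is minimal among the closed subsets with the lifting property. Let $h$ be its constant. One component of $W$ satisfies $L(e,e;he,he)$ for infinitely many $e$. By Lemma \ref{zoom}, $W$ is thus irreducible. It dominates $\P^m$. Put $w=\dim W$.

For large $n$, put $e=2n$ and $p=\lfloor n^2/2w\rfloor$. In the projective variety of pairs of bidegrees $(e,e)$ and $(he,he)$, choose a component $Y$ which dominates the space of surfaces. Let $(g,v)$ be the generic point of the affine bicone over $Y$. For a point $z$ of the plane with coordinates algebraically independent over $k(g,v)$, put
\[
\xi(z)=([g(z)],[v(z)])\in W.
\]
Choose independent such points $z_1,\dots,z_{2p}$. Write $\xi_i=\xi(z_i)$ and $k_0=k(z_1,\dots,z_{2p})$.

\smallskip
{\em Step 1. For all large $n$, the points $\xi_1,\dots,\xi_p$ are independent generic points of $W$ over $k_0$.}

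Work in a product of standard affine charts containing the $\xi_i$. Let $W_i$ be the locus of $\xi_i$ over $k_0(\xi_1,\dots,\xi_{i-1})$, with dimension $w_i$ and degree $\delta_i$. By symmetry of the $z_i$, the sequence $w_i$ is non-increasing. Suppose that $w_p<w$.

Let $\ell_i$ be the values at $\xi_i$ of $w_i$ general linear functions with coefficients in $k$. Adjoining the $\xi_i$ one at a time, we get
\[
\delta_1\cdots\delta_{2p}=[k_0(\xi_1,\dots,\xi_{2p}):k_0(\ell_1,\dots,\ell_{2p})].
\]
This is at most the number of geometric components of the generic fibre of $(\ell_1,\dots,\ell_{2p})$ on the bicone.

The bicone is a component of a set defined by equations of bounded degree in $O(n^2)$ variables. The fibre is open in its intersection with at most $n^2$ quadrics. By B\'ezout's inequality \cite{He}, $\prod\delta_i\le C^{n^2}$ with $C$ independent of $n$. Hence $\delta_i\le\delta$ for some $i>p$, where $\delta$ is independent of $n$.

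A general linear projection to $\A^{w_i+1}$ is dominant on $W$, and maps $W_i$ into a hypersurface of degree at most $\delta$. Let $k'$ be the algebraic closure of the field generated over $k$ by the $z_j$ with $j\ne i$, and by $\xi_1,\dots,\xi_{i-1}$. We obtain a form $P(z;\cdot)$ of bidegree $(\delta,\delta)$ on $\P^m\times\P^N$, with coefficients in $k'[z]$. It does not vanish on $W$, and
\begin{equation}\label{relation}
P(z;g(z),v(z))=0\quad\text{identically in }z.
\end{equation}

The identity \eqref{relation} holds on the locus $Y'$ of $([g],[v])$ over $k'$. The image of $Y'$ in the projective space of surfaces is closed, of codimension at most $2pw\le n^2$. Let $g'$ be any surface of bidegree $(n,n)$ over $k'$. Its multiples by polynomials of bidegree $(n,n)$ form a projective subspace of dimension greater than $n^2$, which must meet this image. As $P$ is bihomogeneous, the multiplier can be removed. So every such $g'$ has a lift of bidegree $(2hn,2hn)$ satisfying \eqref{relation}.

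Choose $z_0\in k'^2$ such that $P(z_0;\cdot)$ does not vanish on $W$. For $\lambda\ne0$, the substitution $z\mapsto z_0+\lambda z$ permutes the surfaces. So the last assertion holds with $P(z_0+\lambda z;\cdot)$ in place of $P$. By closedness it holds for $\lambda=0$ as well. By Lemma \ref{zoom}, the set $W\cap\{P(z_0;\cdot)=0\}$ satisfies $L(a,b;4ha,4hb)$ for all $a,b\le n$.

These are closed conditions, defined over $k$, on the projective space of forms of bidegree $(\delta,\delta)$ modulo those vanishing on $W$. If $w_p<w$ for infinitely many $n$, any finitely many of them have a common solution. By Noetherianity all of them do. This contradicts the minimality of $W$.

\smallskip
{\em Step 2. Rational connectedness.}

Let $W\dashrightarrow Q\to\P^m$ be the relative maximal rationally connected fibration, with $Q$ projective. The generic fibre of the first map is geometrically rationally connected. No component of the geometric generic fibre of the second is uniruled (\cite[IV.5]{Ko96}, \cite{GHS}). We show that $s=\dim Q-m$ is zero.

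Take $n$ large. Denote by $q(z)\in Q$ and $b(z)\in\P^m$ the images of $\xi(z)$; they are generic points, by Step 1. In this step, algebraic dependence is over $k$ with all auxiliary coordinates of points adjoined.

A lift to $Q$ of a parametrized curve $\P^1\to\P^m$, with a prescribed generic value at one point, admits no deformation. Otherwise bend-and-break would give a rational curve through that value in a fibre of $Q\to\P^m$ (see \cite[\S3]{GHMS}). Consequently:
\begin{quote}
$(*)$ if $z,z'$ lie on a horizontal or vertical line $\Lambda$, then $q(z')$ is algebraic over $q(z)$ and the parametrized curve $[g]|_\Lambda$.
\end{quote}

Take independent transcendentals $y_0,y_1,x_1,\dots,x_{2s+1}$, where $2s\le e$. Let $\Theta$ be the algebraic closure of the field generated by the coefficients of $g(\cdot,y_0)$ and $g(\cdot,y_1)$, and by $q(x_1,y_0)$ and $q(x_1,y_1)$. By $(*)$ it contains all $q(x_j,y_0)$ and $q(x_j,y_1)$. Write
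\[
g(x_j,y)=\sum_{l=0}^e\alpha_{j,l}\,(y-y_0)^l(y_1-y)^{e-l}.
\]
The vectors $\alpha_{j,0}$ and $\alpha_{j,e}$ are defined over $\Theta$. By Lagrange interpolation, the entries of the $\alpha_{j,l}$ with $0<l<e$ are algebraically independent over the coefficients of $g(\cdot,y_0)$ and $g(\cdot,y_1)$. The field $\Theta$ has transcendence degree at most $2s$ over these coefficients. So for some $j$, the entries of $\alpha_{j,1},\dots,\alpha_{j,e-1}$ remain independent over $\Theta$.

Replace $\alpha_{j,l}$ by $\lambda\mu^l\alpha_{j,l}$, with $\lambda,\mu\in\Theta$, so that the first entries of $\alpha_{j,0}$ and $\alpha_{j,e}$ equal $1$. This only reparametrizes the curve, fixing its two marked points. By $(*)$, $q(x_j,y_1)$ is algebraic over $q(x_j,y_0)$, $b(x_j,y_1)$ and the middle coefficients. The latter are independent over $\Theta$, and may therefore be omitted.

Thus $q(x,y)$ is algebraic over $q(x,y_0)$ and $b(x,y)$, whenever $x,y,y_0$ are independent transcendentals. Apply $(*)$ on the line $y=y_0$. It follows that $q(z_1),\dots,q(z_p)$ are algebraic over $b(z_1),\dots,b(z_p)$, the coefficients of $g(\cdot,y_0)$, and one value of $q$ on that line. By Step 1,
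\[
p(m+s)\le pm+(m+1)(e+1)+s.
\]
Since $p$ grows quadratically with $e$, this forces $s=0$.

\smallskip
{\em Step 3.} Let $Z\to W$ be a projective resolution. Step 2 gives (ii). The inverse map $W\dashrightarrow Z$ is given by fixed bihomogeneous forms, which do not all vanish at the generic point $\xi_1$. So $Z$ satisfies $L(e,e;h'e,h'e)$ for a fixed $h'$ and all large even $e$. Lemma \ref{zoom} gives (i).
\end{proof}

\section{Singular systems in two variables}\label{sec-two}

\subsection{Nearby points on rationally connected varieties}

A field is large if a smooth connected variety over it, having one rational point, has a Zariski dense set of them. Fraction fields of nontrivial henselian valuation rings are large. We use Koll\'ar's theorem \cite[1.4, 1.10]{Ko99}: {\em over a large field, each rational point of a smooth projective, geometrically rationally connected variety is the image of $0$ under a very free morphism from $\P^1$ defined over that field.}

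Recall that evaluation at $0$ and $\infty$ is a smooth morphism on the scheme of very free curves \cite[II.3.5]{Ko96}. We write $v\sim v'$ if two rational points are joined by a chain of very free curves over the ground field, each running from its value at $0$ to its value at $\infty$. All rational points on one such curve are equivalent. A chain can be made longer by cutting a curve at a third point.

Let $Z$ be as in Proposition \ref{heart}. Choose a nonzero polynomial $\Delta$ on $\A^m\subset\P^m$ such that, over $\{\Delta\ne0\}$, the morphism $Z\to\P^m$ is smooth and its geometric fibres have rationally connected components.

\begin{lemma}\label{uniform}
There are integers $c,c'$ with the following properties. Let $E\supset k$ be a complete valued field, trivially valued on $k$. Let $\theta,\theta'\in E^m$ be integral, and let $\sigma\in E$ satisfy $0<|\sigma|<1$ and $|\sigma|\le|\Delta(\theta)|$.
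\begin{enumerate}
\item Two points of $Z_\theta(E)$ at distance at most $|\sigma|^c$ are equivalent.
\item If $|\theta-\theta'|\le|\sigma|^{c'}$, every point of $Z_{\theta'}(E)$ is at distance less than $|\sigma|^c$ from a point of $Z_\theta(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails for every $c$, and form an ultraproduct of counterexamples. Its valuation ring $O$ is henselian. Put $\mathfrak p=\bigcap_j\sigma^jO$. Then $O'=O_{\mathfrak p}=O[1/\sigma]$ is henselian, and $Z_\theta$ is smooth and projective over $O'$. The residue field $\kappa$ of $O'$ is the fraction field of $O/\mathfrak p$, and so is large.

The two points have the same image in $Z_\theta(\kappa)$. Choose a very free curve over $\kappa$ sending $0$ to this image, and lift its value at $\infty$ to a point of $Z_\theta(O')$. By smoothness of evaluation, the curve lifts to a very free curve joining this point to either of the two given points. By \L o\'s's theorem, this contradicts the choice of the counterexamples.

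Now fix $c$, and suppose that (ii) fails for every $c'$. In the ultraproduct, $\theta$ and $\theta'$ have the same image in $\kappa^m$. The reduction of the given point then lifts to $Z_\theta(O')$, by Hensel's lemma. The distance between the two points is less than every power of $|\sigma|$, again a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{two}}

Let $R=k[[x,y]]$ and $K=K_2$. Let $f$ be a system of forms over $R$, of degrees $d_l$, in $N>\sum d_l^2$ variables.

\smallskip
{\em Step 1. An algebraic family.}

Let $E\subset K$ be the field generated over $k$ by $x$ and the coefficients of $f$. Choose a transcendence basis $t=(t_1,\dots,t_m)$ of $E$ inside $R$. Put $E_0=k(t)$ and $\nu=[E:E_0]$. Let $X=\{f=0\}\subset\P^{N-1}_E$. Embed the Weil restriction of $\P^{N-1}_E$ to $E_0$ in some $\P^{M}$. Let $W\subset\P^m\times\P^M$ be the closure of the Weil restriction of $X$. We claim that $W$ has the lifting property.

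Let $g$ be the generic surface of bidegree $(e,e)$, over an algebraically closed field $k'$. It defines an embedding $E_0\to k'(x,y)$. The algebra $E\otimes_{E_0}k'(x,y)$ is a field. Indeed, let $E/E_0$ be generated by a root of a monic irreducible polynomial over $k[t]$. By Bertini's theorem, this polynomial stays irreducible on a general line. Such a line is a particular surface, and irreducibility is an open condition on the surface.

Written in a basis of $E/E_0$, each form of $f$ becomes $\nu$ forms in $\nu N$ variables. Their coefficients may be taken to be forms of a fixed degree $\gamma$ on $\P^m$. Substitute $g$, and look for a solution of bidegree $(he,he)$. There are $\nu N(he+1)^2$ unknowns, and at most
\[
\nu\sum_l(d_l+\gamma/h)^2(he+1)^2
\]
homogeneous equations. So a nonzero solution exists for a suitable $h$ independent of $e$. It is a point of $X$ over the field $E\otimes_{E_0}k'(x,y)$, and its coordinates in $\P^M$ are fixed forms in $g$ and the solution. The claim follows from Lemma \ref{zoom}.

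Let $Z$ be given by Proposition \ref{heart}. It is enough to show that $Z_t(K)\ne\emptyset$. Indeed, such a point gives a point of $X(E\otimes_{E_0}K)$, and hence of $X(K)$.

\smallskip
{\em Step 2. An approximate solution.}

Let $\Delta,c,c'$ be as in Lemma \ref{uniform}, and put $\sigma=x\Delta(t)\ne0$. After a linear change of coordinates in $R$, we have $\sigma(0,y)\ne0$. Weierstrass division gives $t'\in k[[x]][y]^m$ with $t'\equiv t$ modulo $\sigma^{c'}$.

Truncate $t'$ modulo $x^a$. By the lifting property, the truncation has a lift to $Z$ whose degree in $y$ is bounded independently of $a$. We may take it not divisible by $x$. Hence a fixed homogeneous system over $k[[x]]$, in the coefficients of the powers of $y$, has primitive solutions modulo every $x^a$. By Greenberg's theorem \cite{Gr} it has a primitive solution.

We thus get a point $v'\in Z_{t'}(K)$. Since $A=R[1/\sigma]$ is a Dedekind domain, $v'\in Z_{t'}(A)$.

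\smallskip
{\em Step 3. Gluing.}

The scheme $Y=Z_t$ is smooth and projective over the Tate ring $A$. Let $\omega\in\cM$. By Lemma \ref{uniform}, there are points of $Y(\cH(\omega))$ at distance less than $|\sigma|^c$ from $v'(\omega)$, and they all lie in one class for $\sim$. Call a section of $Y$ over $\cO(\Sigma)$ {\em admissible} if its value lies in this class at every point of a neighbourhood of $\Sigma$.

We apply Lemma \ref{cutting} to the existence of an admissible section. It holds for points, by Lemma \ref{local} and the continuity of the distance. Condition (ii) is clear.

Let $v_\pm$ be admissible sections over $\Sigma_\pm$, where the wall $\Sigma_0$ has depth $1$ in the sense of the proof of Theorem \ref{tate-main}. Let $S_l$ be the scheme of chains of $l$ very free curves in the fibres of $Y$. Evaluation at the $l+1$ vertices is a smooth morphism $S_l\to Y^{l+1}$.

For $\omega\in\Sigma_0$ we have $v_-(\omega)\sim v_+(\omega)$. By Lemma \ref{local}, the fibre of $S_l$ over $(v_-,v_+)$ has a section over $\cO(\omega)$ for all large $l$. By Abhyankar's inequality, cells of depth $2$ are empty. So the general walls inside $\Sigma_0$ are empty, and sections glue trivially across them. By Lemma \ref{cutting}, this fibre has a section $s$ over $\cO(\Sigma_0)$ for some $l$. It lies in a quasi-projective open part of $S_l$, and defines a chain in the sense of Definition \ref{def-chain}, for the trivial action of $\G_m$.

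Apply Proposition \ref{gluing} with $\eta=|\sigma|^c$, on a neighbourhood small enough for the values of $v_\pm$ to lie in the distinguished classes. By Lemma \ref{uniform}(i), the resulting section over $\cO(\Sigma)$ is admissible. Lemma \ref{cutting} now gives $Y(A)\ne\emptyset$, and so $Z_t(K)\neq\emptyset$. \qed

\end{document}
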